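\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\def\E{{\mathbb E}}\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}
\def\bE{{\mathbf E}}\def\bP{{\mathbf P}}
\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}\def\cG{{\mathcal G}}\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}\def\cN{{\mathcal N}}\def\cR{{\mathcal R}}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[A sine law for the 2D-VRJP]{A sine law for the localization of the 2D-Vertex Reinforced Jump Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
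\begin{abstract}
Let $u$ be the mixing field of the Vertex Reinforced Jump Process (VRJP) on $\Z^2$ with constant conductances $W$. We prove that there is a length $\xi(W)=e^{(2\pi+o(1))W}$ such that, for every $0<s<1$,
$$\E(e^{su_y})=\exp\big(-(\sin\pi s+o(1))\,|y|/\xi(W)\big)$$
as $W\to\infty$, uniformly in $|y|\ge W^2\xi(W)$. The upper bound holds for all conductances bounded by $W$. We compare the VRJP with a VRJP in a random environment which is self-dual, and the duality reduces the result to the law of sines in a Euclidean triangle.
\end{abstract}
\maketitle

On a locally finite graph with conductances $(W_{i,j})$, the Vertex Reinforced Jump Process (VRJP) moves from $i$ to a neighbour $j$ at rate $W_{i,j}(1+\ell_j)$, where $\ell_j$ is the time it has already spent at $j$. It was first studied by Davis and Volkov \cite{DV}. Sabot and Tarr\`es \cite{ST} showed that on a finite graph it is, up to a time change, a Markov jump process in a random potential $u$. The law of this mixing field is a marginal of the supersymmetric hyperbolic sigma model \cite{DSZ}.

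Localization is measured by the moments $\E(e^{su_y})$, $0<s<1$. They decay exponentially when the conductances are small \cite{DS,ACK}, and they do not decay in dimension $d\ge3$ when the conductances are large \cite{DSZ}. On $\Z^2$ with conductances at most $W$, Sabot \cite{Sabot} proved the bound $|y|^{-\eta}$, with $\eta$ proportional to $s^2(1-s)^2/(W+1)$. Kozma and Peled \cite{KP} obtained a power law independently. In 2026, exponential decay at all temperatures was proved for the planar $O(n)$ models \cite{OAI1,DHY}, and the asymptotics of the mass was found for $O(4)$ \cite{OAI2}. For the present model, Wang and Zeng proved exponential decay of small fractional moments for every $W$ (we quote their result from \cite[Remark~2]{BDKV}).

In this paper we determine how the rate of decay depends on $s$ at weak reinforcement: it is asymptotically proportional to $\sin\pi s$. The proof has two parts. The first is a comparison between networks by differential inequalities, in the spirit of Aizenman and Grimmett \cite{AG}. It rests on an infinitesimal form of Poudevigne's monotonicity theorem \cite{Pou}. The second is a duality for the VRJP whose conductances are given by a Whittaker (or Toda) field. Such fields come from the log-gamma polymer \cite{COSZ}, and the joint law of the conductances and of $u$ is a supersymmetric analogue of the matrix Whittaker measures of \cite{ABO}. The duality is a lattice version of the self-duality of hyperbolic sigma models known in physics.

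\section{Statement of the results}
\subsection{The mixing field of the VRJP}
A network is a finite set $V$ with conductances $W_{x,y}=W_{y,x}\ge0$ which make it connected. For $u:V\to\R$ we set $\psi=e^u$ and $c_{x,y}=W_{x,y}\psi_x\psi_y$. Let $\cD(c)$ be the sum over the spanning trees of $\prod c_e$. The mixing field of the VRJP started at $a$ has the law
\begin{equation}\label{Q}
\Q_a(du)=(2\pi)^{-\frac{|V|-1}2}\,e^{-\sum_eW_e(\cosh\nabla_eu-1)}\sqrt{\cD(c)}\;\psi_a\prod_{x\in V}\psi_x^{-1}\,du
\end{equation}
on $\{u_a=0\}$. We write $\E_a$ for the expectation. If $\Phi(\psi)$ is homogeneous of degree one, then $\E_a(\Phi)$ does not depend on $a$.

Let $H$ be the matrix with $H_{x,y}=-W_{x,y}$ for $x\ne y$ and $H_{x,x}=\sum_yW_{x,y}\psi_y/\psi_x$, so that $H\psi=0$. Let $H_U$ be its restriction to $U\subset V$. The following properties are proved in \cite{STZ,SZ}.

\begin{theoA}\label{A}
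Let $a\notin U$ and $\eta_x=\sum_{y\notin U}W_{x,y}$. Under $\Q_a$:
\begin{enumerate}
\item[(i)] The diagonal of $H_U$ has the density
$$(2\pi)^{-|U|/2}\,\mathbf 1_{H_U>0}\,(\det H_U)^{-1/2}\exp\big(-\tfrac12\langle1,H_U1\rangle-\tfrac12\langle\eta,H_U^{-1}\eta\rangle+\langle\eta,1\rangle\big).$$
This is a probability density for every $\eta\ge0$.
\item[(ii)] Given $H_U$, the restriction of $u$ to $U^c$ is the mixing field for the conductances $W_{x,y}+(WH_U^{-1}W)_{x,y}$.
\item[(iii)] If $U'$ is disjoint from $U$ and not adjacent to it, then $H_U$ and $H_{U'}$ are independent.
\end{enumerate}
\end{theoA}
In (iii), $U'$ may contain $a$. (In \cite{STZ} an independent Gamma variable is added to $H_{a,a}$. It is removed by dividing the Laplace transforms.)

\subsection{Main results}
Let $V_N=\Z^2\cap[-N,N]^2$, and let $\Q^N$ be the mixing field started at $0$ on $V_N$ with wired boundary condition. We denote by $|\cdot|$ the Euclidean norm.

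\begin{thm}\label{main}
There is a function $\xi$, with $\ln\xi(W)\sim2\pi W$, with the following property. Let $0<s<1$, $\eps>0$, $W\ge W_0(s,\eps)$ and $|y|\ge W^2\xi(W)$.
\begin{enumerate}
\item[(i)] If $W_{i,j}\le W$ for all $i\sim j$, then for all $N$ such that $y\in V_N$,
$$\E^{\Q^N}(e^{su_y})\le\exp\Big(-(\sin\pi s-\eps)\,\frac{\min(|y|,N)}{\xi(W)}\Big).$$
\item[(ii)] If $W_{i,j}\ge W$ for all $i\sim j$, then for all $N\ge3|y|$,
$$\E^{\Q^N}(e^{su_y})\ge\exp\Big(-(\sin\pi s+\eps)\,\frac{|y|}{\xi(W)}\Big).$$
\end{enumerate}
\end{thm}

\begin{rmk}
Taking $s=\vartheta/\pi$ in (i), with $N\ge|y|$, we get
$$\Q^N\big(u_y\ge-\pi\cos\vartheta\,|y|/\xi\big)\le\exp\big(-(\sin\vartheta-\vartheta\cos\vartheta-\eps)|y|/\xi\big).$$
The expansion of $\sin\pi s$ has no quadratic term, like the moment exponents of the stochastic heat equation \cite{DT}. A sine is also the usual form of the masses of bound states in integrable field theories \cite{ZZ}.
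\end{rmk}

Sections \ref{s2} to \ref{s4} show that a bounded, slowly varying change $W\to W+U$ of the conductances multiplies lengths by $e^{-2\pi U}$. Section \ref{s5} contains the duality. In Section \ref{s6} we apply it when $e^{-2\pi U}$ is the metric of a doubled triangle.

\section{A priori estimates on finite graphs}\label{s2}
\subsection{The derivative with respect to a conductance}
As in \cite{Pou}, we reduce to two vertices. Fix $x\ne y$, and let $U=V\setminus\{x,y\}$ and $K=K_{x,y}=W_{x,y}+(WH_U^{-1}W)_{x,y}$. Then $K\psi_x\psi_y$ is the effective conductance between $x$ and $y$ for the conductances $c$. Put $\theta=u_x-u_y$. With the normalization $\psi_x\psi_y=1$ we have
$$\psi=\psi(\theta)=Ae^{\theta/2}+Be^{-\theta/2},$$
where the vectors $A,B\ge0$ depend only on $H_U$. We call this curve a \emph{fibre} of $\{x,y\}$. By Theorem \ref{A}(ii), if $\Phi$ is homogeneous of degree one,
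\begin{equation}\label{fibre}
\E_a(\Phi)=\E_y\int\Phi(\psi(\theta))\,q_K(\theta)\,d\theta,\qquad q_K(\theta)=\sqrt{K/2\pi}\;e^{-K(\cosh\theta-1)}.
\end{equation}
For $e=\{x,y\}$ we set
$$\kappa_e=\int_0^\infty e^{-t(1+\cosh\theta)}(1+t/K)^{-3/2}\,dt\in(0,\tfrac12).$$
Let $g^v$ be the potential of the unit current from $v$ to $a$ for the conductances $c$, and let $G^v_e=\psi_x\psi_y\nabla_eg^v$.

\begin{lem}\label{deriv}
Let $\Phi$ be a $C^2$ function of $(\psi_v)_{v\ne a}$ whose derivatives of order at most two are bounded by a polynomial in the $\psi_v^{\pm1}$. Then
$$\frac{\partial}{\partial W_e}\E_a(\Phi)=-\E_a\Big(\kappa_e\sum_{v,v'}\partial_v\partial_{v'}\Phi\;\psi_v\psi_{v'}\,G_e^vG_e^{v'}\Big).$$
\end{lem}
\begin{proof}
Extend $\Phi$ by homogeneity. In \eqref{fibre} the law of $H_U$ does not depend on $W_e$, and $\partial K/\partial W_e=1$. A direct computation gives $K^{-2}(\partial_\theta^2-\frac14)q_K=(\partial_K^2-2\partial_K)q_K$. Multiplying by $e^{-2K}$ and integrating from $K$ to $\infty$, we get
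$$\partial_Kq_K=-(\partial_\theta^2-\tfrac14)(K^{-2}\kappa_e\,q_K).$$
We integrate by parts. Since $\psi''=\psi/4$, we have $(\partial_\theta^2-\frac14)\Phi(\psi(\theta))=\Phi''(\psi',\psi')$. Now $\psi'=\psi(h-\frac12)$, where $h=Ae^{\theta/2}/\psi$ is $c$-harmonic on $U$, with $h_x=1$ and $h_y=0$. As $\Phi''\psi=0$, we may replace $\psi'$ by $\psi(h-h_a)$. Finally $h_v-h_a=K\psi_x\psi_y(g^v_x-g^v_y)$ by reciprocity.
\end{proof}

We use the lemma in two situations. In each there are an expectation $\E$ and a potential $g$, and we put
$$G_e=\psi_x\psi_y\nabla_eg,\qquad e=\{x,y\}.$$

\emph{The case of two sources.} For $p\in\R$ let $F_p(a,b)=\E_a(\psi_b^p)$. For $p\ne0,1$ let
$$d_p(a,b)=-\frac{\ln F_p(a,b)}{p(1-p)}\ge0.$$
Here $\E=\E^p_{a,b}$ refers to the probability proportional to $\psi_b^p\,\Q_a$, and $g=g^b$. Lemma \ref{deriv} gives
\begin{equation}\label{dd}
\partial_{W_e}d_p(a,b)=-\E(\kappa_eG_e^2).
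\end{equation}

\emph{The wired case.} Let $D\subset\Z^2$ be finite. We contract $D^c$ to one vertex, which we take as starting point, so that $\psi=1$ on $D^c$. Given a function $\ell$ on $D^c$, let $g$ be its $c$-harmonic extension. Let $\cC=\sum c_e(\nabla_eg)^2$, the sum being over the edges which meet $D$. Then
\begin{equation}\label{dC}
\partial_{W_e}\E(\cC)=2\,\E(\kappa_eG_e^2).
\end{equation}
Indeed, with $\eta^\ell_x=\sum_{y\notin D}W_{x,y}\ell_y$, we have $\psi=H_D^{-1}\eta$ and
\begin{equation}\label{C}
\cC=\langle\eta^{\ell^2},\psi\rangle-\langle\eta^\ell,H_D^{-1}\eta^\ell\rangle.
\end{equation}
Differentiating the total mass in Theorem \ref{A}(i) with respect to $\eta$ shows that $\psi$ has mean $1$ and covariance $\E(H_D^{-1})$. Thus $\E(\cC)=\langle\eta^{\ell^2},1\rangle-\Var\langle\eta^\ell,\psi\rangle$. If $e$ has an endpoint outside $D$, we subtract a constant so that $\ell$ vanishes there. Then $\eta^\ell$ and $\eta^{\ell^2}$ do not depend on $W_e$, and \eqref{dC} follows from Lemma \ref{deriv}, since $g=\sum_v\eta_v^\ell\psi_vg^v$ on $D$.

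\begin{lem}\label{remez}
In both cases, let $X=1$ or $X=G_e^2$. On the fibres of any pair $\{x,y\}$ with $K\ge1$,
$$\E\big(X\,\mathbf 1_{\sqrt K|\theta|>t}\mid H_U\big)\le Ce^{-t^2/4}\,\E(X\mid H_U),$$
where $C$ depends only on $p$. In particular $\E(\kappa_eG_e^2)\ge c\,\E(G_e^2)$ if $W_e\ge1$.
\end{lem}
\begin{proof}
With two sources, normalize $g_y=0$. Then $\phi=\psi g$ solves $H\phi=\mathbf 1_b/\psi_b-\mathbf 1_a/\psi_a$, and $G_{i,j}=\psi_i\phi_j-\psi_j\phi_i$. On a fibre, $H_{V\setminus y}^{-1}=H_U^{-1}+K^{-1}e^\theta A\otimes A$. Hence $\psi_a\psi_bG_e$ is a Laurent polynomial of bounded degree in $e^{\theta/2}$. In the wired case, extend $\ell$ to $D$ and write $g=\ell+\sum_{v\in D}\sum_{v'}c_{v,v'}(\ell_{v'}-\ell_v)g^v$. It follows that $G_e$ is such a polynomial divided by a power of the value of $\psi(\theta)$ at the contracted vertex.

The conditional law of $\theta$, weighted by $X$, is therefore proportional to $P^2\,\omega\,q_K$, where $P$ is such a polynomial and $|(\ln\omega)'|\le C$. By equivalence of norms on polynomials in $\sqrt K(e^{\theta/2}-1)$, $P(\theta)^2$ is at most $Ce^{C|\theta|}(1+K\theta^2)^C$ times the mean of $P^2$ on $[-K^{-1/2},K^{-1/2}]$. This gives the bound.
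\end{proof}

\subsection{First consequences}
We write $F_s(A,b)$ when a set $A$ has been contracted to a point. Part (i) below is Poudevigne's theorem.

\begin{coro}\label{mono}
Let $p\ne0,1$ and $0<s<1$.
\begin{enumerate}
\item[(i)] $d_p(a,b)$ is non-increasing in each conductance, and $F_s(a,b)$ does not decrease when vertices are identified.
\item[(ii)] If a vertex $z$ separates $a$ from $b$, then $d_p(a,b)=d_p(a,z)+d_p(z,b)$. A part of the network attached at a single vertex does not affect the field on the rest.
\item[(iii)] $F_s(a,b)=F_s(b,a)=F_{1-s}(a,b)$ and $F_s(A,b)\le\sum_{z\in A}F_s(z,b)$.
\end{enumerate}
\end{coro}
\begin{proof}
(i) follows from \eqref{dd}, since $x$ and $y$ become identified as $W_{x,y}\to\infty$, by Laplace's method in \eqref{Q}. For (ii), the density \eqref{Q} factorizes.

By \eqref{fibre}, $F_s(a,b)=\E_b(f_s(K_{a,b}))$ with $f_s(K)=\int e^{(s-1/2)\theta}q_K\,d\theta$, which gives the symmetries. The function $f_s$ increases by (i), and $f_s(K)/\sqrt K$ decreases, so $f_s$ is subadditive. For $U=V\setminus(A\cup\{b\})$, the law of $H_U$ is not changed by contracting $A$. Since the entries of $H_U^{-1}$ increase with $U$, we have $K_{A,b}\le\sum_{z\in A}K_{z,b}$.
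\end{proof}

It follows that, if a set $A$ separates $a$ from $b$,
\begin{equation}\label{SL}
F_s(a,b)\le F_s(a,A)\sum_{z\in A}F_s(z,b).
\end{equation}
We also note three consequences of the Cauchy--Schwarz and Jensen inequalities. For \eqref{move1}, where $p>0$, one writes $\E^s_{a,b}$ with respect to $\Q_x$.
\begin{gather}
F_p(x,z)^2\le F_{2p-1}(x,y)\,F_{2p}(y,z),\label{tri}\\
2p\,\E^s_{a,b}|u_x-u_y|\le\ln(F_{2p}+F_{-2p})(x,y)+\ln\big(F_2(x,a)+F_2(x,b)\big)-2\ln F_s(a,b),\label{move1}\\
\ln F_s(a',b')\ge\ln F_s(a,b)-\E^s_{a,b}\big(|u_a-u_{a'}|+|u_b-u_{b'}|\big).\label{move2}
\end{gather}

The next statement is a form of the result of Wang and Zeng. We give a proof in order to be self-contained. Let $B_n=\{x\in\Z^2:|x|<n\}$.

\begin{prop}\label{exp}
For any constant conductances $W$ and $0<s<1$, the quantity $\varphi_n=F_s(0,B_n^c)$ decays exponentially.
\end{prop}
\begin{proof}
We may assume $W\ge1$, and we let the conductance vary in $[W,2W]$. Constants depend on $W$. A unit flow from $0$ to $B_n^c$ has squared $\ell^2$ norm at least $c\ln n$. By \eqref{dd} and Lemma \ref{remez}, $\varphi_n\to0$. The same holds for the conductance $2W$.

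Consider the wired case with $D=B_{4n}\setminus B_n$, where $\ell=1$ on $B_n$ and $\ell=0$ outside $B_{4n}$. Let $m(w)=\E(\cC)$ for the conductance $w$. Let $f$ be an extension of $\ell$ whose gradient is $O(1/n)$ and supported in $B_{3n}\setminus B_{2n}$. On that set, for fixed $\eps>0$, the probability that $c_e>\eps$ is at most some $\pi_n\to0$, by the first step and monotonicity. We split $\cC=w\sum G_e\nabla_ef$ according to whether $c_e\le\eps$. The Cauchy--Schwarz inequality, \eqref{dC} and Lemma \ref{remez} give
$$m\le C\sqrt{\eps m}+C\sqrt{\pi_nm'}.$$
Since $m$ increases, either $m(W)\le4C^2\eps$, or $m^2\le4C^2\pi_nm'$ on $[W,2W]$, and then $m(W)\le4C^2\pi_n$. Thus $m(W)\to0$.

By \eqref{C}, $\cC$ has the law of the variable $K$ between the two sides of the annulus, contracted separately. Hence $F_s(B_n,B_{4n}^c)\to0$. Putting annuli in series, we see that $\varphi_n$ decays faster than any power. Finally \eqref{SL} gives $\varphi_n\le Cr\varphi_r\varphi_{n-r-1}$, and we choose $r$ with $Cr\varphi_r<1$.
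\end{proof}

\section{Comparison of elliptic networks}\label{s3}
\subsection{Local estimates}
In this section $W$ is large, and constants may depend on $p$ and on a fixed number $C_0$. We set
$$\lambda=\ln W,\qquad m_0=e^{\lambda^2},\qquad M=e^{\lambda^3},\qquad\delta=\lambda^5W^{-1/2}.$$
A \emph{bond} is a pair of points of $\Z^2$ at distance at most $C_0$. Sums over $e$ run over all bonds. A network is \emph{elliptic} if its conductances are carried by bonds and are at most $C_0W$, and if any two lattice neighbours are joined by a path of at most $C_0$ bonds with $W_e\ge W/C_0$.

With two sources, $V$ is the set of lattice points of a Euclidean square, of any size and orientation. In the wired case we take $B_{n-C_0}\subset D\subset B_n$ with $M^{1/4}\le n\le M^{1/2}$, and $\ell(x)=x_1$. We put
$$\cN=\sum_e\E(G_e^2).$$
Let $Q(z,r)=z+[-r,r]^2$. We denote by $\|\cdot\|_{q,Q}$ the $L^q$ norm for the uniform probability on the bonds of $Q$, and we omit $q=2$.

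When $u$ is bounded, the conductances $c/W$ are uniformly elliptic, and we use the classical estimates for them. These are the Caccioppoli inequality, the H\"older continuity of harmonic functions, and Meyers' estimate (see \cite{Gia}; the proofs use only the Caccioppoli and Sobolev--Poincar\'e inequalities, and apply on these graphs). The last one gives $q_0>2$ such that, if $\nabla^*(c\nabla v)=W\nabla^*f$ in $2Q$ and $2\le q\le q_0$, then
$$\|\nabla v\|_{q,Q}\le C\big(\|\nabla v\|_{2Q}+\|f\|_{q,2Q}\big).$$
It holds up to a free or Dirichlet boundary of a square or a disc.

\begin{lem}\label{good}
\begin{enumerate}
\item[(i)] For $X=1$ or $X=G_e^2$, $r\ge2$ and $0<t\le1$,
$$\E\big(X;\ \osc_{Q(z,r)}u>t\big)\le r^Ce^{-cWt^2/\ln r}\,\E(X).$$
\item[(ii)] If $r\ge C$ and $\osc_{Q(z,2r)}u\le1$, then the unit current between any two vertices satisfies $\sum_{e\subset Q(z,r)}G_e^2\le CW^{-2}\ln r$.
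\item[(iii)] The bonds within distance $3m_0$ of the boundary or of a source contribute at most $O(W^{-\infty})\,\cN+\lambda^CW^{-2}$ to $\cN$.
\end{enumerate}
\end{lem}
By (i), the complement of the event $\cG_z=\{\osc_{Q(z,10M)}u\le\delta\}$ carries at most a fraction $e^{-c\lambda^7}$ of each $\E(G_e^2)$. We neglect it from now on. On $\cG_z$ the bonds near $z$ have $K_e\ge cW$ and $\kappa_e=\frac12+O(\delta^2)$. In the wired case $\cN\asymp n^2$.

\begin{proof}
(i) We use an induction on scales, as in \cite{DSZ}. Lemma \ref{remez} applies first to the bonds with $W_e\ge W/C_0$. Suppose that $|u_x-u_y|\le t$ for these bonds and for all pairs at distance at most $r'$ in some square. Consider a pair at distance at most $2r'$ in the square shrunk by $Cr'$. Within distance $Cr'$ of this pair, $u$ oscillates by at most $C$, so that $K_{x,y}\ge cW/\ln r$. We apply Lemma \ref{remez} to all these pairs, for all dyadic $r'\le4r$.

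(ii) Normalize $u_z=0$. Add to $Q(z,r)$ the short paths joining its lattice neighbours. The resulting subnetwork has effective resistances at most $CW^{-1}\ln r$. Let $\mathcal E$ be the energy of $g$ in it. The current through each level set of $g$ is at most $1$, so that $\mathcal E\le\osc g\le(C\mathcal EW^{-1}\ln r)^{1/2}$.

(iii) Within distance $3M$ of a source we use (ii). We cover the rest of the boundary by squares of radius $M$, or by a single square in the wired case. By the Meyers and H\"older inequalities, the layer carries at most a fraction $C(m_0/M^{1/4})^c$ of the energy of the doubled squares.
\end{proof}

\begin{lem}\label{resample}
Consider the case of two sources. Let $Q$ be a square of centre $z$ and radius between $C$ and $m_0$, such that $5Q$ lies in $V$ and contains no source.
\begin{enumerate}
\item[(i)] If $x,y\in Q$ and $\mathcal B$ is a quadratic form with $|\mathcal B(G)|\le\|G\|_Q^2$, then
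$$\big|\E\big((u_x-u_y)\,\mathcal B(G);\ \cG_z\big)\big|\le\lambda^CW^{-1}\,\E\|G\|_{4Q}^2.$$
\item[(ii)] Suppose that $Q$ and its neighbours lie in a square $S\subset3Q$ on which the restricted network is elliptic. If the event $\mathcal A$ depends only on $H_Q$, then
$$\E\big(\|G\|_Q^2;\ \mathcal A\cap\cG_z\big)\le\lambda^C|Q|^2\,\Q_a(\mathcal A)\,\E\|G\|_{4Q}^2.$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $u\in\cG_z$. Let $u'$ be such that $H'=H$ outside a set $S\subset3Q$ and $\osc_Su'\le\delta$. We claim that
\begin{equation}\label{stab}
\osc_V(u'-u)\le2\delta,\qquad\|G'-G\|_{4Q}\le\lambda^C\delta\,|S|\,\min(\|G\|_{4Q},\|G'\|_{4Q}).
\end{equation}
Let $L=\nabla^*c\nabla$. The ratio $r=\psi'/\psi$ satisfies $Lr=0$ outside $S$, so the first bound is the maximum principle. Normalize $\psi_z=1$, $r_b=1$ and $g_z=0$. From $L'(g/r)=rLg-gLr$ we get $g'=g/r+\sum_{v\in S}g_v(Lr)_v\,g'^{\,v}$, up to a constant. Hence, with bars for means over the two endpoints,
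$$G'_e=\bar r_eG_e-\psi_x\psi_y\,\bar g_e\nabla_er+\sum_{v\in S}g_v(Lr)_v\,G'^{\,v}_e.$$
Here $|r-1|\le C\delta$ and $|Lr|\le CW\delta$, so the energy of $r$ is at most $CW\delta^2|S|$. Moreover $\max_{4Q}g^2\le\lambda^C\sum_{4Q}G_e^2$, and Lemma \ref{good}(ii) bounds $G'^{\,v}$. Since the roles of $u$ and $u'$ can be exchanged, this gives \eqref{stab}.

(i) On each fibre of $\{x,y\}$ we compare $\theta$ with $-\theta$. We may replace $\cG_z$ by its union with its image under this reflection. The densities at $\pm\theta$ have ratio $1+O(\delta)$, and \eqref{stab} holds with $|S|=2$. The expectation is thus at most $\lambda^C\delta^2\,\E\|G\|^2_{4Q}$ in absolute value.

(ii) Let $u,u'$ have law $\Q_a$, with $H'_{S^c}=H_{S^c}$, and be independent given this matrix. By Theorem \ref{A}(iii), $H_Q$ is independent of $u'$. The proof of Lemma \ref{good}(i), applied to the pairs of $S$, works conditionally on $H_{S^c}$. So $\osc_Su'\le\delta$ with probability at least $1/2$ given $u$. On this event and $\cG_z$, \eqref{stab} gives $\psi_b^p\|G\|_Q^2\le\lambda^C|S|^2\psi_b'^{\,p}\|G'\|^2_{4Q}$, where $\psi_a=\psi'_a=1$. We multiply by $\mathbf 1_{\mathcal A}$ and take expectations.
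\end{proof}

\subsection{Small perturbations}
A perturbation which is small in the mean acts on $d_p$ as it acts on ordinary resistances. Fix a smooth non-zero $\chi\ge0$ supported in $[-\frac14,\frac14]^2$, and let $\chi_Q$ be its rescaling to a square $Q$. We evaluate it on a bond at the first endpoint.

\begin{prop}\label{tree}
Let $(W^t)_{0\le t\le1}$ be a Lipschitz path of elliptic networks on a square, with $|\dot W_e|\le CW$, and let $W\le m\le m_0/100$. Assume that for almost all $t$ and all squares $Q\subset V$ of radius $m$:
\begin{enumerate}
\item[(a)] $\|\dot W\|_{q,Q}\le W^{1-c(q)}$ for each fixed $q<\infty$, with $c(q)>0$;
\item[(b)] for some fixed $\eps>0$, every function $h$ which is $W^t$-harmonic in $Q$ satisfies
$$\sum\chi_Q\dot W(\nabla h)^2\ge\eps\sum\chi_Q(\nabla h)^2-o(1)\sum_Q(\nabla h)^2.$$
\end{enumerate}
Then, for large $W$ and all $a,b$, we have $d_p^{W^1}(a,b)\le d_p^{W^0}(a,b)+1$.
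\end{prop}
\begin{proof}
Let $Q$ have its centre $z$ at distance at least $m_0$ from the boundary and the sources. We work on $\cG_z$ with $u_z=0$, and we put $\sigma_e=u_x+u_y$. Let $h$ be $W^t$-harmonic in $Q$ with the boundary values of $g$. Then $\nabla g-\nabla h=-Y_Q((e^\sigma-1)\nabla g)$, where the deterministic operator $Y_Q$ is bounded in $L^{q_0}$. Let $E$ be the orthogonal projection of $G$ on the gradients of the functions which are $W^t$-harmonic in $8Q$. By Meyers' estimate,
$$\nabla h=E+O(\delta),\qquad G=\nabla h+(1-Y_Q)(\sigma E)+O(\delta^2),$$
where the errors are in the norm $\|\cdot\|_{q_0,Q}$ and in units of $\|G\|_{8Q}$. With $1/q=1-2/q_0$, it follows that
$$2\sum\chi_Q\dot W\kappa G^2=\sum\chi_Q\dot W(\nabla h)^2+2\sum\chi_Q\dot WE\,(1-Y_Q)(\sigma E)+O\Big(\delta^2\|\dot W\|_{q,Q}\sum_{8Q}G^2\Big).$$

We show that the middle term has a small expectation. By the Caccioppoli and Poincar\'e inequalities, the restriction of harmonic gradients to a smaller concentric square has singular values $O(i^{-1/2})$. We compose three such restrictions and use Meyers' estimate. This gives an orthonormal basis $(e_i)$ of the harmonic gradients in $8Q$ with $\sum_i\|e_i\|_{q_0,Q}\le C$. Expanding $E$ in this basis, the middle term becomes
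$$\sum_{i,j}\sum_{x\in Q}T^x_{i,j}\,(u_x-u_z)\,\langle G,e_i\rangle\langle G,e_j\rangle,\qquad\sum_{i,j,x}|T_{i,j}^x|\le C|Q|\,\|\dot W\|_{q,Q},$$
with deterministic coefficients. By Lemma \ref{resample}(i) and (a), its expectation is $o(1)\sum_{32Q}\E(G^2)$.

We now use (b) and sum over $Q$. With Lemma \ref{good}(iii) we get $\sum_e\dot W_e\,\E(\kappa_eG_e^2)\ge(c\eps-o(1))\cN-\lambda^C/W$. We conclude by \eqref{dd}.
\end{proof}

\subsection{Periodic networks}
For a periodic elliptic network, let $\cH$ be the two-dimensional space of periodic gradients of harmonic functions.

\begin{lem}\label{per}
If the periods are generated by two vectors of length at most $R$, $R'\ge CR$, and $h$ is harmonic in $Q(0,3R')$, then the mean over $z\in Q(0,R')$ of $\inf_{f\in\cH}\|\nabla h-f\|^2_{Q(z,2R)}$ is at most $R^CR'^{-2}\|\nabla h\|^2_{Q(0,3R')}$.
\end{lem}
\begin{proof}
Let $D_1,D_2$ be the differences along the two generators. The functions $D_ih$ are harmonic, so by Caccioppoli's inequality $\|\nabla D_ih\|^2_{Q(0,2R')}$ satisfies the stated bound. Subtract from $h$ the harmonic function with periodic gradient and increments $D_ih(z)$. On $Q(z,4R)$ the difference is harmonic, and it is periodic up to $R^C\max|\nabla D_ih|$. The Laplacian of the quotient torus has a gap at least $WR^{-C}$. Hence the difference is constant up to an error of the same form.
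\end{proof}

We identify $\Z^2$ with $\Z[i]$ and fix $\zeta\in\Z[i]$ with $|\zeta|^2$ odd. Each lattice point has a unique closest point in $\zeta\Z[i]$, and this defines \emph{tiles}. Let $w^1$ be the network $\Z^2$ with unit conductances. Let $w^0$ be the square lattice $\zeta\Z[i]$ with unit conductances, where each other point is attached as a leaf, by a unit conductance, to the centre of its tile. We put $w^t=(1-t)w^0+tw^1$. For $\omega\asymp W$, the networks $\omega w^t$ are elliptic on the squares and discs made of tiles. They are invariant under the group $\Gamma$ generated by the translations in $\zeta\Z[i]$ and the rotation by $\pi/2$.

\begin{prop}\label{ratio}
There is a continuous function $\beta(t,\omega)$, bounded in terms of $\zeta$ only, such that for the network $\omega w^t$
$$\sum_e(w^1_e-w^0_e-\beta w^t_e)\,\E(\kappa_eG_e^2)=O\big(W^{-20}\cN+\lambda^CW^{-2}\big).$$
The same function serves in the two cases, for all domains made of tiles, all sources and all $p$.
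\end{prop}
\begin{proof}
An \emph{observable} of range $m$ is a quadratic form $X(u,G)$ in the restriction of $G$ to $Q(0,m)$, whose coefficients are functions of $(u_x-u_0)_{x\in Q(0,m)}$. We require $m$, the coefficients and their Lipschitz constants to be bounded by a power of $W$. Its \emph{size} is the best constant in $|X|\le C\|G\|^2_{Q(0,m)}$ when $\osc u\le\delta$ and $G$ comes from a $c$-harmonic potential in $Q(0,m)$.

Let $\phi$ be a $1/m_0$-Lipschitz cutoff which vanishes within distance $m_0$ of the boundary and the sources, and equals $1$ beyond distance $2m_0$. We set
$$[X]=\sum_{\gamma\in\Gamma}\phi(\gamma0)\,\E(X\circ\gamma).$$
Up to $O(W^{-\infty})\cN$, $[X]$ is bounded by $C\cN$ times the size of $X$, and it does not change when $X$ is moved by an element of $\Gamma$ over a distance $W^C$. Let $N(G)$ be the sum of $G_e^2$ over the bonds which meet the tile of $0$.

\emph{Claim.} If $X$ has size at most $1$, there are a number $\mu=O(1)$ and an observable $X'$ of size at most $C\delta$, depending only on $X$ and on the periodic network, such that
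$$[X]=\mu[N]+[X']+O(W^{-40}\cN).$$

To prove it, we truncate $u-u_0$ at $\pm1$ and compose $X$ with the orthogonal projection on the fields which come from $c$-harmonic potentials. We may thus assume that $|X|\le C\|G\|^2_{Q(0,m)}$ for all $G$ when $\osc u\le\delta$. Let $m\ll m'\ll R\ll R'$ be sufficiently separated powers of $W$. Let $\bar X$ and $\bar N$ be the means of $X\circ\gamma$ and $N\circ\gamma$ over $\gamma0\in Q(0,R)$.

For $Q'=Q(z,m')$, the function $\hat\psi=H_{Q'}^{-1}\eta$ solves $H\hat\psi=0$ in $Q'$ with boundary value $1$. Hence $\hat\psi/\psi$ is $c$-harmonic in $Q'$. On $\cG_z$, H\"older continuity gives $\osc_{Q(z,m)}(u-\ln\hat\psi)\le C(m/m')^c$. We may therefore replace $u$ by $\ln\hat\psi$ in each term of $\bar X$.

By Theorem \ref{A}, the terms then have a range of dependence $Cm'$ under $\Q_a$. Their laws are $\Gamma$-covariant and depend only on the periodic network. A quadratic form on $\cH$ which is invariant under the rotation is a multiple of $N$. By Hoeffding's inequality there is thus $\mu=O(1)$ such that $Z=\bar X-\mu\bar N$ is $O(W^{-40})$ on the unit ball of $\cH$, outside an event of $\Q_a$-probability $e^{-R}$ which depends on $H_{Q(0,2R)}$. This event can be neglected. With two sources this is Lemma \ref{resample}(ii), and in the wired case we have $\sum G_e^2\le Cn^2$ on $\cG_0$.

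Let $\Pi$ be the orthogonal projection on $\cH$ in $Q(0,2R)$. Let $X'$ be the mean of the translates of $Z(u,G)-Z(u,\Pi G)$ by the periods in $Q(0,R')$. Then $[Z]=[X']+O(W^{-40}\cN)$. Each translate is at most $C\|G\|\,\|G-\Pi G\|$ on its square. If $\osc u\le\delta$ and $G$ comes from a $c$-harmonic potential in $Q(0,3R')$, then $G$ differs from a $w^t$-harmonic gradient by a relative error $C\delta$ in $L^2$. By Lemma \ref{per}, $X'$ has size at most $C\delta$. The claim is proved.

Iterating it a bounded number of times, we get $[X]=\mu(X)[N]+O(W^{-30}\cN)$. We apply this to the sums $X_0$ of $w_e^t\kappa_eG_e^2$ and $X_1$ of $(w^1_e-w^0_e)\kappa_eG_e^2$ over a period. They are observables up to a relative error $W^{-40}$. Indeed $K_e$ lies between its values in $Q(0,m)$ with free and with wired boundary. These have ratio $1+O(m^{-c})$, by H\"older continuity of the difference of the two dipole potentials.

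Finally we define $\beta$ so that the sum in the statement vanishes in one fixed wired domain. There $[X_0]\asymp[N]\asymp\cN$. By Lemma \ref{good}(iii), $\mu(X_0)\ge c$ and $\beta=\mu(X_1)/\mu(X_0)+O(W^{-30})$. The same lemma then gives the statement in general.
\end{proof}

\section{Back to the $\Z^2$ lattice}\label{s4}
\subsection{A change of scale}
We identify the effect of $\beta$ in the wired case. For constant conductances $W$, let $\mathcal E(W,D)=\E(\cC)/|D|$.

\begin{lem}\label{calib}
If $D$ is as in Section \ref{s3} and invariant under the rotation by $\pi/2$, then
$$\mathcal E(W,D)=W-\frac{\ln n}{2\pi}+c_1+e(W,D)+O(W^{-\infty}),\qquad|e|+W|\partial_We|\le\lambda^C/W,$$
where $c_1$ is an absolute constant.
\end{lem}
\begin{proof}
Put $r=1/W$. The function $\Phi(\psi)=r\,\cC/|D|$ does not depend on $r$, nor do the currents $I^v=WG^v$ and the ratios $W/K_e$. By Lemma \ref{deriv}, differentiating an expectation in $r$ amounts to applying
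$$\partial_r+\mathcal L,\qquad\mathcal L\Phi=\sum_e\kappa_e\,\Phi''(\psi I_e,\psi I_e).$$
Consider a small complex polydisc $\{\max_x|\psi_x-1|<c\}$. By a Neumann series in $\ell^2$, $\Phi$, $\kappa_e$ and $\partial_r\kappa_e$ are analytic and bounded there, and $\sum_e|I_e^v|^2\le C\ln n$. With independent random signs $\sigma_e$, $\mathcal L\Phi$ is the mean of $\Phi''(\psi\sum\sigma_eI_e,\psi\sum\sigma_e\kappa_eI_e)$. The sup norms of these two vectors have second moments $O(\ln^2n)$. By Cauchy's estimates, $|(\partial_r+\mathcal L)^2\Phi|\le\lambda^C$ in a smaller polydisc.

We multiply $\Phi$ by a product of smooth cutoffs which restrict each $u_x$ to $[-2,2]$. Outside the polydisc, $(\partial_r+\mathcal L)^2\Phi$ is then at most $n^C$. By Lemma \ref{good}(i), the second derivative of $\E(\Phi)$ is at most $\lambda^C$ on $(0,C/W]$. The cutoff changes the expectation by $O(W^{-\infty})$: use $\cC\le\langle\eta^{\ell^2},\psi\rangle$ and Lemma \ref{good}(i) under the measures $\Q_x$. It remains to identify the first two Taylor coefficients at $r=0$, for fixed $D$.

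Let $Z(a)$ be the integral over $(u_x)_{x\in D}$ of $(2\pi)^{-|D|/2}e^{-W\sum(\cosh\nabla u-1)}\sqrt{\det H_D}$, where $u=a\ell$ outside $D$. The map from $u$ to the diagonal of $H_D$ has Jacobian $\det H_D$. With $\eta^\pm=\eta^{\exp(\pm a\ell)}$, Theorem \ref{A}(i) gives
$$Z(a)=\E\exp\big(\tfrac12\langle\eta,H_D^{-1}\eta\rangle-\tfrac12\langle\eta^-,H_D^{-1}\eta^+\rangle\big).$$
By \eqref{C}, $\E(\cC)=-(\ln Z)''(0)$. Laplace's method at $u=ax_1$ gives, smoothly in $a$,
$$\ln Z(a)=-Wn_1(\cosh a-1)+\frac12\ln\frac{\det(-\Delta+2\cosh a-2)}{\det(-\Delta_a)}+O(1/W).$$
Here $n_1=|D|+O(n)$ is the number of horizontal edges, and $\Delta_a$ is the Dirichlet Laplacian with weight $\cosh a$ on these edges. By symmetry, $\partial_a^2\ln\det(-\Delta_a)=|D|/2$ at $a=0$. So the first two terms of $\E(\cC)$ are $Wn_1-\tr(-\Delta)^{-1}+|D|/4$. We conclude with the classical estimate (see \cite{LL})
$$(-\Delta)^{-1}(x,x)=\frac1{2\pi}\ln\frac{(n+1)^2-|x|^2}{n}+c_0+O\Big(\frac1{n+1-|x|}\Big).\qedhere$$
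\end{proof}

\begin{prop}\label{step}
For large $W$ there are numbers $T^\pm_\zeta(W)=W+\frac{1}{2\pi}\ln|\zeta|+o(1)$, independent of $p$, with the following property. Let $Q$ be a square of $\Z^2$, let $\hat Q$ be the union of the tiles centred in $\zeta Q$, and let $\hat a,\hat b$ belong to the tiles of $\zeta a,\zeta b$. For constant conductances and $W\ge W_0(p,\zeta)$,
$$d_p^{\,T^+_\zeta(W),\hat Q}(\hat a,\hat b)-1\le d_p^{\,W,Q}(a,b)\le d_p^{\,T^-_\zeta(W),\hat Q}(\hat a,\hat b)+1.$$
Moreover, if $|W-W'|\le1$,
\begin{equation}\label{lip}
|T_\zeta^+(W)-T_\zeta^-(W')|\le(1+W^{-3/2})|W-W'|+W^{-7}.
\end{equation}
\end{prop}
\begin{proof}
Let $\omega^\pm$ solve $\dot\omega=(-\beta(t,\omega)\pm W^{-10})\,\omega$ with $\omega(0)=W$, and put $T_\zeta^\pm(W)=\omega^\pm(1)$. By Proposition \ref{ratio} and \eqref{dd}, along the path $\omega^\pm(t)w^t$ we have $\pm\frac{d}{dt}d_p\le\lambda^C/W$. At $t=0$ the leaves contribute $O(1/W)$ to $d_p$. This gives the inequalities.

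Now let $D=B_n$ with $n\asymp M^{1/3}$, and consider the wired case in $\hat D$. By \eqref{dC}, $\E(\cC)/|\hat D|$ varies by $O(W^{-9})$ along both paths. At $t=0$ it equals $\mathcal E(W,D)$, because $\E(\cC)$ is a rotation invariant quadratic form in the slope of $\ell$. Hence $T=T_\zeta^\pm(W)$ satisfies
$$T+e(T,\hat D)=W+\tfrac1{2\pi}\ln|\zeta|+e(W,D)+O(W^{-9}).$$
The same $D$ serves for $W$ and $W'$, which gives \eqref{lip}.
\end{proof}

\subsection{The rate of decay}
Let $d_p(W,n)$ be the value of $d_p$ between $0$ and $(n,n)$ in the square $[0,n]^2$, with constant conductances $W$ and free boundary. It is subadditive in $n$ by Corollary \ref{mono}. We define
$$\nu_p(W)=\lim_{n\to\infty}\frac{d_p(W,n)}{\sqrt2\,n},\qquad\mu_s=s(1-s)\nu_s,\qquad\xi=\frac1{\mu_{1/2}}.$$
By Proposition \ref{exp}, $\xi$ is finite. The function $s\mapsto\mu_s$ is concave and symmetric, so $\mu_s\asymp1/\xi$ for each $0<s<1$.

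\begin{prop}\label{hom}
Let $0<s<1$, $p\in\R$ and $\eps>0$. The following holds for large constant conductances $W$.
\begin{enumerate}
\item[(i)] $\nu_s(W+t)/\nu_s(W)\to e^{-2\pi t}$ locally uniformly in $t$. In particular $\ln\xi\sim2\pi W$.
\item[(ii)] $d_s(W,n)\le(1+\eps)\nu_s\sqrt2\,n+CW$.
\item[(iii)] In any square, $|\ln F_p(x,y)|\le C_p(W+|x-y|/\xi)$.
\item[(iv)] In any subgraph of $\Z^2$ of diameter at most $n$, $d_s(x,y)\ge(1-\eps)\nu_s|x-y|-C\ln n$.
\item[(v)] If $W\ge\ln^3n$ and $p\neq0,1$, then $d_p(W,n)\le C_pW^{-1}\ln n$.
\end{enumerate}
Here $n\ge2$.
\end{prop}
\begin{proof}
(i) For an odd integer $\zeta$, Proposition \ref{step} gives $\nu_s(T_\zeta^+W)\le\nu_s(W)/\zeta\le\nu_s(T_\zeta^-W)$. The ratios of odd integers are dense and $\nu_s$ is monotone.

(ii) Fix $W_0$ large and let $W_j^\pm=(T_3^\pm)^j(W_0)$. These sequences grow linearly, so $|W_j^+-W_j^-|\le\eps$ by \eqref{lip}. For large $W$ we can choose $j$, and an odd $\zeta$ bounded in terms of $\eps$, with $W-\eps\le T_\zeta^+(W_j^+)\le W$. We apply Proposition \ref{step} $j+1$ times, and we handle the remainders of the divisions by subadditivity. For some $n'\le n/(3^j\zeta)$ we get
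$$d_p(W,n)\le d_p(W_0,n')+CW\le(1+\eps)\frac{\nu_p(W_0)}{3^j\zeta}\sqrt2\,n+C'W.$$
On the other hand $\nu_s(W_0)/(3^j\zeta)\le\nu_s(T_\zeta^-W_j^-)\le(1+C\eps)\nu_s(W)$, by (i).

(iii) Since $\nu_p(W_0)/\nu_{1/2}(W_0)$ is finite, the previous argument gives the bound when $x$ and $y$ lie on a common diagonal. Any two points of a square are joined inside it by one edge and two diagonal segments. We use \eqref{tri} for the upper bound on $F_p$, and $F_pF_{-p}\ge1$ for the lower bound.

(iv) Consider first a square of side $n$, and put $j(x)=x_1+x_2$. Suppose $j(x)<j(y)$, and let $S$ be the part of the square where $j(x)\le j\le j(y)$. By Corollary \ref{mono}, $F_s(x,y)\le\sum F_s^S(z,z')$, where $z$ and $z'$ run over the two extreme lines of $S$. We reflect $S$ repeatedly in these lines, join the copies at the images of $z$ and $z'$, and insert the chain along the diagonal of a large square. This shows that $d_s^S(z,z')\ge\nu_s(j(y)-j(x))/\sqrt2$. Hence
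$$d_s(x,y)\ge\nu_s|j(y)-j(x)|/\sqrt2-C\ln n.$$
A general subgraph lies in some $\hat Q$. By Proposition \ref{step} and (i), the same bound holds, up to a factor $1-o(1)$, for the component of $y-x$ in the direction $\zeta(1+i)$. Finitely many $\zeta$ approximate all directions within $\eps$.

(v) Lemma \ref{good}(i) with $t=1$ and Lemma \ref{good}(ii) give $\cN\le CW^{-2}\ln n$. We integrate \eqref{dd} from $W$ to $\infty$.
\end{proof}

From (iii), \eqref{move2}, and \eqref{move1} with $p$ large, we get the following.
\begin{coro}\label{shift}
In a square of side $n\ge W^2\xi$, with conductances at least $W-C$ on the lattice edges, moving $a$ and $b$ by $o(n)$ changes $d_s(a,b)$ by $o(n/\xi)$.
\end{coro}

\subsection{Bounded anisotropy}
For a symmetric $2\times2$ matrix $B$, let $W^B$ be the following network. The horizontal edges have conductance $W+B_{11}-|B_{12}|$, the vertical edges $W+B_{22}-|B_{12}|$, and the bonds in the direction $(1,\pm1)$ have conductance $(B_{12})_\pm$. Its conductivity matrix is $WI+B$.

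\begin{prop}\label{aniso}
For bounded $B$ and $n\ge W^2\xi$, the network $W^B$ on $[0,n]^2$ satisfies
$$d_s(x,y)\ge e^{-\pi\tr B}\,\nu_s(W)\,|x-y|-o(n/\xi).$$
For $x=0$ and $y=(n,n)$, equality holds up to $o(n/\xi)$.
\end{prop}
\begin{proof}
By symmetry we assume $B_{22}\ge B_{11}$. Choose rationals $\gamma_1\ge0$ and $\gamma_2$, with denominator $\lfloor W^2\rfloor$, such that $W\gamma_1=\frac12(B_{22}-B_{11})+o(1)$ and $W\gamma_2=B_{12}+o(1)$. Let $L^{B'}$ be the image of $W^{B'}$ under
$$x\mapsto(x_1+\lfloor\gamma_2x_2\rfloor,\ x_2+\lfloor\gamma_1x_2\rfloor),$$
where each point of an omitted row is attached to the point below it by a conductance $W$. The network $(1-t)W^{B'}+tL^{B'}$ is elliptic and periodic. Let $\Sigma(t,B')$ be its homogenized conductivity matrix, that is, the energy per site on $\cH$ as a function of the slope.

For bounded $B'$, this network differs from the constant one by $O(1)$, except on a set of bonds of density $O(1/W)$. So an element $f\in\cH$ of unit slope is within $O(W^{-1/2})$ in $L^2$ of a constant gradient. A variation $\dot W$ of the network changes $\Sigma$ by the mean per site of $\dot Wf^2$. It follows that $\Sigma$ is Lipschitz in $t$, uniformly in $W$, and that $\Sigma(t,B')-B'$ is $o(1)$-Lipschitz in $B'$.

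By the contraction principle, there is a bounded Lipschitz path $B'(t)$, starting at $B$, such that $\Sigma(t,B'(t))=WI+B\pm\eps tI$. If $J$ is the linear part of the map above, then $\Sigma(1,B')=J(WI+B')J^T/\det J$. Hence $B'(1)=(\frac12\tr B\pm\eps)I+o(1)$. We extend the path by moving $B'$ linearly to $(\frac12\tr B\pm2\eps)I$, with $t=1$.

Proposition \ref{tree} applies to this path, traversed backwards for the sign $-$. Indeed (a) is clear, and (b) follows from Lemma \ref{per} when $m$ is a large power of $W$. Apart from its leaves, the final network is a subgraph of $\Z^2$ with conductances $W+\frac12\tr B\pm2\eps$. Its embedding moves points by $O(n/W)$, and it contains a square of side $n-O(n/W)$. We conclude by Proposition \ref{hom}(i), (ii), (iv), and by Corollary \ref{shift} applied to $W^B$.
\end{proof}

\section{A self-dual environment}\label{s5}
\subsection{The construction}
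Fix $s,s'>0$ with $s+s'<1$. On the cylinder of the points $z=t+i\tau$, $\tau\in\R/2\pi\Z$, let
$$U_*(z)=\frac{s\,t}{2\pi}+\frac{s+s'}{2\pi}\ln|1-e^{-z}|.$$
By the Schwarz--Christoffel formula, the metric $e^{-2\pi U_*}|dz|$ is that of two copies of a Euclidean triangle glued along their boundaries. The vertices are $0$, $+\infty$ and $-\infty$, and the angles at the last two are $\pi s$ and $\pi s'$. The distances from $0$ to $\pm\infty$ are attained along the real axis. They are the beta integrals
\begin{equation}\label{sines}
l_+=\mathrm B(s,1-s-s'),\qquad l_-=\mathrm B(s',1-s-s'),\qquad\text{and}\quad l_+\sin\pi s=l_-\sin\pi s'.
\end{equation}

Fix a small $\epsilon>0$, and call \emph{zones} the three sets $\{|z|\le\epsilon\}$, $\{t\ge1/\epsilon\}$ and $\{t\le-1/\epsilon\}$. We modify $U_*$ in the zones into a smooth function $U$, even in $\tau$. A bar denotes the mean in $\tau$. We first convolve $U_*$ with a radial bump of radius $\epsilon$. We then cut off $U-\bar U$ smoothly for $|t|\in[1/\epsilon,1/\epsilon+1]$. Finally we subtract $\int(U-\bar U)\,dt$ times a fixed bump of integral one in $t\in[1/\epsilon,1/\epsilon+1]$. The function
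$$\Psi=\int_{-\infty}^t(U-\bar U)$$
then has compact support, and we put $U^\perp=\partial_\tau\Psi$. The Laplacian $\Delta U$ has mass $s+s'$ in the first zone, mass $0$ in the other two, and vanishes elsewhere. The quantities $\int|\Delta U|$, $\sup|U^\perp|$, and $\sup|U-U_*|$ in the two outer zones, are bounded independently of $\epsilon$.

We set
$$\cR=W^{10},\qquad k=\lfloor\cR\,\xi(W)\rfloor,\qquad L=k^{20},$$
so that $\ln k=O(W)$. Our graph has the vertices $(j,l)$ with $|j|\le L$, $l\in\Z/2k\Z$ and $j+l$ even. The oriented edges are $(j,l)\to(j+1,l\pm1)$, and we say that they have type $\pm$. This is a cylinder of $\Z^2$ with a diagonal axis. A \emph{row} is a set $\{j=\text{const}\}$, and a \emph{layer} is the set of the $2k$ edges between two rows. The vertex $(j,l)$ is placed at $z=\frac\pi k(j+i(l-\frac12))$. For an edge $e$ of type $\pm$ we put
$$\alpha_e=W+U\pm U^\perp,$$
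evaluated at the midpoint of $e$.

Let $\cK$ be the space of the gradients $\nabla\rho$ of the functions $\rho$ which are constant on each of the two extreme rows. The \emph{environment} is $W_e=e^{\nabla_e\rho}$, where $\nabla\rho$ has the law $\bP$ on $\cK$ with density proportional to
\begin{equation}\label{toda}
\exp\sum_e\big(\alpha_e\nabla_e\rho-e^{\nabla_e\rho}\big).
\end{equation}
We write $\bE$ for the expectation. The quantities $F_p$, $d_p$ and $\E^p_{a,b}$ now refer to a given environment. Let $o=(0,0)$, and let $o_\pm$ be the first vertices of the line $l=0$ in the two outer zones.

\subsection{The duality}
\begin{prop}\label{dual}
We have
$$\bE\big(F_{s'}(o_-,o)\big)=\bE\Big(F_s(o_+,o)\;\E^s_{o_+,o}\big(e^{\langle\omega,u\rangle+X}\big)\Big).$$
Here $\omega$ is a deterministic signed measure of total mass zero, whose total variation is bounded independently of $\epsilon$. Its mass in each zone and its variation outside the zones are $O(1/k)$. Moreover
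$$|X|\le C_\epsilon\big(1+\max_e|\ln W_e|\big)+Ck\,\Omega,$$
where $\Omega$ is the sum of the oscillations of $u$ and of $\ln W_e$ on the first $k^2$ rows and on the last $k^2$ rows.
\end{prop}
\begin{proof}
Put $\varphi^\pm=\rho\pm u$. By \eqref{Q} and \eqref{toda}, the expectation of a homogeneous function of $\psi$ of degree one is its integral against a constant times
\begin{equation}\label{joint}
\exp\Big(\langle\alpha,\nabla\rho\rangle-\frac12\sum_e\big(e^{\nabla_e\varphi^+}+e^{\nabla_e\varphi^-}\big)\Big)\sqrt{\cD(c)}\prod_x\psi_x^{-1}.
\end{equation}
The fields are taken modulo constants, and $c_e=\exp(\varphi^+_y-\varphi^-_x)$ for an edge $e=(x\to y)$.

The points $(j,l)$ with $j+l$ odd form a second graph, on which we define $\alpha$ by the same formula. The reflection $l\mapsto1-l$ exchanges the two graphs and preserves $\alpha$. We extend the fields by
$$\varphi^+(L+1,l)=2\rho_L-\varphi^-(L-1,l),\qquad\varphi^-(-L-1,l)=2\rho_{-L}-\varphi^+(-L+1,l),$$
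where $\rho_{\pm L}$ are the values on the extreme rows. On the second graph we define
$$\tilde\varphi^+(j,l)=\varphi^-(j-1,l),\qquad\tilde\varphi^-(j,l)=\varphi^+(j+1,l).$$
Then $\tilde\rho=\rho_{\pm L}$ on the extreme rows. Composed with the reflection, this map is a linear involution, so it preserves the Lebesgue measure. We compute the left side of the statement on the second graph, and we compare the factors of \eqref{joint} for the two graphs.

\emph{The exponential terms.} Their sum is unchanged, since the terms are permuted.

\emph{The linear term.} Write $e\pm1$ for the edge $e$ shifted by $\pm1$ in $j$. When this leaves the cylinder, we put $\alpha_{e\pm1}=\alpha_e$. Then
$$\langle\alpha,\nabla\tilde\rho\rangle-\langle\alpha,\nabla\rho\rangle=\frac12\sum_e(\alpha_{e+1}+\alpha_{e-1}-2\alpha_e)\ln W_e-\frac12\sum_e(\alpha_{e+1}-\alpha_{e-1})\nabla_eu.$$
The coefficients of the first sum have $\ell^1$ norm at most $C_\epsilon$, and we include it in $X$. We sum the second by parts. Since $\partial_tU^\perp=\partial_\tau U$, the coefficient of $u_x$ is $\frac{2\pi^2}{k^2}\Delta U+O(k^{-3})$ on a compact part of the cylinder, and $2\pi^2/k^2$ is the area per vertex. Elsewhere the coefficient vanishes, except on the last two rows, which carry the mass $-s$, and on the first two rows, which carry the mass $-s'$.

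\emph{The spanning trees.} Each edge $e$ crosses exactly one edge $\tilde e$ of the second graph, and $\tilde c_{\tilde e}=1/c_e$. The planar dual of the first graph is the second one with each extreme row contracted. If $\cD^w$ denotes its tree sum, then $\cD(c)=\cD^w(\tilde c)\prod c_e$. Let $c_-$ and $c_+$ be the geometric means of $c$ on the first and the last layer. Summing the definitions row by row, we find
$$\frac12\sum_e\ln c_e-\sum u+\sum\tilde u=-\frac k2\ln(c_-c_+).$$

By the transfer current theorem \cite{LP}, $\cD^w(\tilde c)/\cD(\tilde c)$ is the determinant of the energy form of the $2(k-1)$ unit currents between consecutive vertices of the extreme rows. By Rayleigh's principle, this form lies between those obtained by contracting and by deleting all but the first and last $k^2$ rows. Both are block diagonal. For unit conductances they agree up to a factor $1+O(e^{-ck})$, because the non-constant Fourier modes decay at rate at least $c/k$ per row. Also, for unit conductances, $\cD^w=\cD$ by the duality itself. Hence
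$$\ln\frac{\cD^w(\tilde c)}{\cD(\tilde c)}=(k-1)\ln(c_-c_+)+O(1+k\Omega).$$
Altogether,
$$\sqrt{\cD(\tilde c)}\prod\tilde\psi^{-1}=(c_-c_+)^{1/2}\,e^{O(1+k\Omega)}\,\sqrt{\cD(c)}\prod\psi^{-1}.$$
Up to a term of $X$, this adds a mass $1$ at each end of the cylinder.

\emph{Conclusion.} The ratio of the two weights is $e^X$ times the exponential of a linear form in $u$, with masses $s+s'$, $1-s$ and $1-s'$ in the zones of $o$, $o_+$ and $o_-$. Moreover
$$\tilde u(j,l)=-\tfrac12\big(u(j-1,l)+u(j+1,l)\big)-\tfrac12\big(\rho(j+1,l)-\rho(j-1,l)\big).$$
So the function which defines $F_{s'}(o_-,o)$ on the second graph removes the mass $s'$ near $o$ and the mass $1-s'$ near $o_-$. There remain the masses $s$ near $o$ and $1-s$ near $o_+$, which are those of $F_s(o_+,o)$. (We enlarge the zones by two rows, so that they contain all these vertices.)
\end{proof}

\subsection{Estimates on the environment}
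The measure $\bP$ is log-concave, and we use three of its properties. Let $w_e=\bE(W_e)$.

First, the midpoint convexity defect of its potential at two environments is $\sum_e(\sqrt{W_e}-\sqrt{W'_e})^2$. As in \cite{Mau}, the Pr\'ekopa--Leindler inequality gives
\begin{equation}\label{PL}
\bP(\mathcal A)\,\bP(\mathcal A')\le\exp\big(-\operatorname{dist}(\mathcal A,\mathcal A')^2\big)
\end{equation}
for the Euclidean distance between the vectors $(\sqrt{W_e})$. The tails of $\ln W_e$ are log-concave, so for large $w_e$ it follows that
\begin{equation}\label{tail}
\bP\big(|\ln(W_e/w_e)|>t\big)\le Ce^{-cw_e\min(t,t^2)}.
\end{equation}
Second, the Brascamp--Lieb inequality \cite{BL} gives, for a function $\Phi$ of the variables $\ln W_e$,
\begin{equation}\label{BL}
\Var\Phi\le\bE\sum_e(\partial_e\Phi)^2/W_e.
\end{equation}
Third, integration by parts gives, for $v\in\cK$,
\begin{equation}\label{IBP}
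\langle v,w-\alpha\rangle=0,\qquad\Cov\Big(\Phi,\sum_ev_eW_e\Big)=\bE(\partial_v\Phi).
\end{equation}
Let $Y$ be the transfer current matrix of $\Z^2$, that is, the orthogonal projection on the gradients in $\ell^2$.

\begin{lem}\label{mean}
Uniformly in $e$, $w_e=\alpha_e+o(\sqrt{\alpha_e/W})$. If $e$ and $e'$ are at bounded distance, and at least $k$ rows away from the ends, then $\alpha_e\Cov(\ln W_e,\ln W_{e'})=Y(e,e')+o(1)$.
\end{lem}
\begin{proof}
Put $f=w-\alpha$. If $\alpha$ is replaced by $\bar\alpha=W+\bar U$, then $f=0$, by symmetry and \eqref{IBP}. The argument below is uniform on the segment from $\bar\alpha$ to $\alpha$. By continuity we may therefore assume that $|f|\le\sqrt{\alpha/W}$.

\emph{Step 1: covariances.} Put $R_e=\ln W_e-W_e/w_e$. For a vector $\gamma$, let $v$ be the projection of $\gamma/w$ on $\cK$ in $\ell^2(w)$. Then
\begin{equation}\label{split}
\sum_e\gamma_e\ln W_e=\sum_ev_eW_e+\langle wv,R\rangle.
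\end{equation}
By \eqref{IBP}, the first term has variance $\sum wv^2$ and is uncorrelated with every $R_e$. By \eqref{BL} and \eqref{tail}, for every vector $\phi$,
\begin{equation}\label{varR}
\Var\langle w\phi,R\rangle\le C\sum\phi_e^2.
\end{equation}
So \eqref{split} has variance $(1+O(1/W))\sum wv^2$. The conductances $w$ are locally constant up to a factor $1+o(1)$, and the free and wired currents of $\Z^2$ coincide. This gives the statement on covariances. Since $Y(e,e)=\frac12$, the quantity $\iota_e=\bE(\ln W_e)-\ln w_e$ equals $-(1+o(1))/(4\alpha_e)$ away from the ends. It is $O(1/\alpha_e)$ everywhere.

\emph{Step 2: transverse differences.} Let $D$ denote the difference under $l\mapsto l+2$. The vector $D\alpha$ is supported where $\alpha=W+O(1)$, and $\sum(D\alpha)^2=O(1)$. We move the parameters linearly from $\alpha$ to $\alpha+D\alpha$, which at the end translates the measure. The derivative of an expectation is its covariance with \eqref{split} for $\gamma=D\alpha$. Thus $|\dot w_e|\le C\sqrt{w_e/W}$, and $w\asymp\alpha$ along the way. Moreover $\dot\iota_e=\Cov(R_e,\langle wv,R\rangle)$, so that \eqref{varR} gives
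$$\sum w^2\dot\iota^2\le C\sum v^2\le CW^{-2}.$$
Hence $\sum\alpha(D\iota)^2\le CW^{-3}$.

Next, $\ln\bar\alpha\in\cK$, and $\alpha-\bar\alpha$ is the gradient of $k\Psi/\pi$ up to $O(k^{-2})$. So $\ln\alpha\in\cK+\varrho$, where $\varrho$ is supported on $O(k^2)$ edges and $|\varrho|+k|D\varrho|=O(W^{-2})$. As $(\bE\ln W_e)_e\in\cK$, we get
$$\phi:=\ln(1+f/\alpha)+\iota+\varrho\in\cK.$$
We have $D\phi=(1+o(1))Df/\alpha+b$ with $\sum\alpha b^2\le CW^{-3}$. Since $f\perp\cK$, we have $\langle Df,D\phi\rangle=0$. Therefore
\begin{equation}\label{H1}
\sum(Df)^2/\alpha+\sum\alpha(D\phi)^2\le CW^{-3}.
\end{equation}

\emph{Step 3: the uniform bound.} Use the exponents $\pm$ for the two edges which leave a vertex. Since $f$ has no divergence, the gradient of $f^++f^-$ is bounded by neighbouring values of $|Df|$. Since $\phi$ has no curl, the gradient of $\phi^+-\phi^-$ is bounded by neighbouring values of $|D\phi|$. Both functions have mean zero on each row. On $k$ consecutive rows, the maximum of such a function is at most $C\sqrt{\ln k}$ times the $\ell^2$ norm of its gradient. By \eqref{H1},
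$$|f^++f^-|+\alpha|\phi^+-\phi^-|\le C\sqrt\alpha/W.$$
By Step 1, $\alpha|\iota^+-\iota^-|=o(\sqrt{\alpha/W})$. Hence $f=o(\sqrt{\alpha/W})$.
\end{proof}

By \eqref{tail} there is a constant $C_1$ such that, with probability tending to $1$,
\begin{equation}\label{typ}
\text{$4\alpha_e/C_1\le W_e\le C_1\alpha_e/4$ for all $e$, and $|\ln(W_e/\alpha_e)|\le k^{-5}$ within $k^2$ rows of the ends.}
\end{equation}
Let $\hat W_e$ be $W_e$ truncated to $[\alpha_e/C_1,C_1\alpha_e]$, and let $Z_e=(\hat W_e-\alpha_e)/\sqrt{\alpha_e}$. Put $m_1=\exp(\lambda^{3/2})$. We call the environment \emph{regular} if the following two conditions hold.
\begin{itemize}
\item At most $\cR$ edges have $W_e>C_1\alpha_e$.
\item In the region $\alpha\le3C_1W$, the means of $Z_e$, $Z_eZ_{e'}$ and $|Z_e|^q$ over the translations in any square of side $m_1$ are within $1/W$ of their expectations. Here $e,e'$ are at distance at most $\lambda$, and $q\le\lambda^{1/4}$ is an integer.
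\end{itemize}
These means are $m_1^{-1+o(1)}$-Lipschitz functions of $(\sqrt{W_e})$. By \eqref{PL} and \eqref{typ}, the environment is regular with probability at least $1-e^{-cW\cR}$.

\begin{prop}\label{box}
There is an absolute constant $c_2>0$ with the following property. Let $\eps>0$, let $r$ be small in terms of $\eps$ and $\epsilon$, and let $W$ be large. In a regular environment, consider the network $\hat W$ restricted to a lattice square of side $n\le rk$, centred at a point $z$ of the region $\alpha\le2C_1W$.
\begin{enumerate}
\item[(i)] For all $x,y$ we have $|\ln F_p(x,y)|\le C_p\big(W+n/\xi(W+U(z))\big)$, where $C_p$ does not depend on $\epsilon$.
\item[(ii)] If $n\asymp k$ and $z$ stays in a compact set, then
$$d_s(x,y)\ge c_2\,e^{-2\pi U(z)}\,\nu_s(W)\,\big(|x-y|-\eps n\big).$$
For the two corners aligned with the axis, the reverse inequality holds with $+\eps n$.
\end{enumerate}
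\end{prop}
\begin{proof}
Put $w=W+U(z)$ and $B_1=\operatorname{diag}(U^\perp(z),-U^\perp(z))$. On the square, $\alpha$ lies between the networks $w^{B_1\pm\eps I}$. We consider the elliptic paths
$$W^t=w^{B(t)}+t(\hat W-\alpha),\qquad B(t)=B_1-(1-t^2)A\pm\eps(2-t)I.$$
Here $A_{ij}=\sum_{e'}Y(e,e')^2$, where $e$ is an edge in the direction $i$ and $e'$ runs over the edges in the direction $j$. By regularity and Lemma \ref{mean}, on squares of side $m_1$ the mean of $Z_e$ is $o(w^{-1/2})$, the mean of $Z_eZ_{e'}$ is $Y(e,e')+o(1)$, and the mean of $|Z_e|^q$ is bounded. In particular condition (a) of Proposition \ref{tree} holds.

We check (b) with $m=m_1^2$. Let $h$ be $W^t$-harmonic in $Q$ with $\|\nabla h\|_Q=1$. In $\frac12Q$ write $h=h_0+v$, where $h_0$ is harmonic for the unit conductances and $v$ vanishes on the boundary. On the support of $\chi_Q$, $\nabla h_0$ is bounded, and it varies by $O(1/m_1)$ over distances $m_1$. By the Meyers and H\"older inequalities, $\nabla v=O(w^{-1/2})$ in $L^q$ for some $q>2$. With sums divided by $|Q|$, we thus have
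$$\sum\chi_Q(\hat W-\alpha)(\nabla h)^2=2\sqrt w\sum\chi_QZ\,\nabla h_0\nabla v+o(1).$$
Let $P=1-\nabla^*\nabla/8$ and $Y_N=\frac18\nabla\sum_{i<N}P^i\nabla^*$, so that $Y_N\to Y$ strongly. For fixed $N$, the equation of $v$ gives
$$\nabla v=P^N\nabla v+Y_N\nabla v=P^N\nabla v-tw^{-1/2}\,Y_N(Z\nabla h_0)+O(1/w)\quad\text{in }L^2.$$
The first term contributes at most $C\|P^NZ\|_Q+o(1)$. This tends to $0$ when $W\to\infty$ and then $N\to\infty$, because $Y\le1$. In the same limit, the second term contributes $-2t\sum\chi_Q\nabla h_0\cdot A\nabla h_0$. Hence
$$\sum\chi_Q\dot W(\nabla h)^2=\sum\chi_Q\nabla h_0\cdot(\dot B-2tA)\nabla h_0+o(1)=\mp\eps\sum\chi_Q|\nabla h_0|^2+o(1).$$

By Proposition \ref{tree} and monotonicity, $d_p$ lies, up to $1$, between its values for the networks $w^{B_1-A\pm2\eps I}$. Since $\tr B_1=0$, Propositions \ref{hom} and \ref{aniso} give the result with $c_2=e^{\pi\tr A}$, after a change of $\eps$.
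\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}
\subsection{The law of sines}
We keep the setting of Section \ref{s5} and evaluate both sides of Proposition \ref{dual}. A length $1$ in the variable $z$ is a length $k/(\sqrt2\pi)$ in the lattice. We put
$$\cR_s=\frac{c_2\,k\,\mu_s(W)}{\sqrt2\,\pi}\asymp\cR.$$
We denote by $o_\epsilon(\cR)$ a quantity whose ratio to $\cR$ tends to $0$ when $W\to\infty$ and then $\epsilon\to0$.

\emph{Step 1: in a regular environment, $\ln F_{s'}(o_-,o)\le-\cR_{s'}l_-+o_\epsilon(\cR)$.}

Raising the small conductances increases $F_{s'}$. Since $|G_e|\le1/W_e$, lowering the at most $\cR$ large ones changes $d_{s'}$ by $O(\cR/W)$, by \eqref{dd}. We may thus use the network $\hat W$.

Let $x$ be a vertex outside the first zone, between the rows of $o_-$ and $o_+$. We apply \eqref{SL} to a discrete circle $A$ of radius $rk/4$ around $x$, and we bound $F_{s'}(x,A)$ by Corollary \ref{mono}(iii) and Proposition \ref{box}(ii). The factors $k^C=e^{O(W)}$ are negligible. So there is $x'\in A$ such that
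$$F_{s'}(x,o)\le\exp\big(-(1-C\eps)\,\cR_{s'}\,e^{-2\pi U(x)}\,|z(x')-z(x)|\big)\,F_{s'}(x',o).$$
If $x'$ lies beyond the row of $o_+$ or of $o_-$, we replace it by a vertex of this row. By \eqref{SL} this costs a factor $k$.

We iterate, starting from $o_-$. Since $F_{s'}\le1$, the sequence reaches the first zone. It follows a path from $o_-$ to this zone, with jumps only inside the outer zones. The zones have small diameters in the doubled triangle. Hence the length of the path is at least $l_-$, up to an error which vanishes with $r$ and $\epsilon$.

\emph{Step 2: if the environment is regular and satisfies \eqref{typ}, then}
\begin{equation}\label{low}
\ln F_s(o_+,o)\ge-\cR_sl_+-o_\epsilon(\cR),\qquad\E^s_{o_+,o}\big(|\langle\omega,u\rangle|+|X|\big)=o_\epsilon(\cR).
\end{equation}

Here $\hat W_e=W_e$. For the first bound we keep only a chain of squares along the axis, joined at their corners. We use Corollary \ref{mono} and Proposition \ref{box}(ii).

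For the second we bound $F_p$ along chains of squares of side at most $rk$, parallel or orthogonal to the axis. There are three regions.
\begin{itemize}
\item Where $\alpha\le2C_1W$ we use Proposition \ref{box}(i). By Proposition \ref{hom}(i), we have $k/\xi(W+U)\le C\cR\max(e^{-2\pi U},e^{-\pi U})$. There are $O(W)$ such squares.
\item Where $2C_1W\le\alpha\le W^4$, the conductances exceed $2W$. By Proposition \ref{hom}(iii), each of the $O(W^4)$ squares contributes $O(W)$.
\item Where $\alpha\ge W^4$, a square contributes $O(\alpha^{-1}\ln k)$, by Proposition \ref{hom}(v). The total is $O(\ln^2k)$.
\end{itemize}
Any two vertices are joined by a bounded number of such chains and of edges. By \eqref{tri}, we get $\ln F_p(x,y)\le C_p\cR$ for all $x,y$, with $C_p$ independent of $\epsilon$. If $x$ and $y$ lie in the same zone, we get $\ln F_p(x,y)\le o_\epsilon(\cR)$. Now \eqref{move1}, with $p$ large, shows that $\E^s_{o_+,o}|u_x-u_y|$ is always $O(\cR)$, and is $o_\epsilon(\cR)$ within a zone. This bounds $\langle\omega,u\rangle$.

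On the $O(k^3)$ edges within $k^2$ rows of the ends we have $W_e\ge k^{18}$. Lemma \ref{remez} gives $\E^s_{o_+,o}|\nabla_eu|\le Ck^{-9}$ there. With \eqref{typ}, we get $\E^s_{o_+,o}|X|=O(W)$.

\emph{Step 3.} By Step 1, the left side of Proposition \ref{dual} is at most $e^{-\cR_{s'}l_-+o_\epsilon(\cR)}+e^{-cW\cR}$. By \eqref{low} and Jensen's inequality, the right side is at least $\frac12e^{-\cR_sl_+-o_\epsilon(\cR)}$. Therefore
$$\limsup_{W\to\infty}\frac{\mu_{s'}\,l_-}{\mu_s\,l_+}\le1.$$
We can exchange $s$ and $s'$. By \eqref{sines}, $\mu_s/\mu_{s'}\to\sin\pi s/\sin\pi s'$ whenever $s+s'<1$. Taking $s'=1/2$ and using $\mu_s=\mu_{1-s}$, we obtain
\begin{equation}\label{law}
\lim_{W\to\infty}\xi(W)\,\mu_s(W)=\sin\pi s,\qquad0<s<1.
\end{equation}

\subsection{End of the proof}
By Corollary \ref{mono}(i) we may assume that all the conductances equal $W$. The asymptotics of $\ln\xi$ is in Proposition \ref{hom}(i).

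(i) Let $n=\min(|y|,N)$, so that $n\ge W^2\xi/2$. Contracting $B_n^c$ and using Corollary \ref{mono}, we get
$$\E^{\Q^N}(e^{su_y})\le F_s(0,B_n^c)\le\sum_{n\le|x|<n+1}F_s(0,x),$$
where the last terms are computed in $[-2n,2n]^2$ with free boundary. Since $\ln n=o(n/\xi)$, the bound follows from Proposition \ref{hom}(iv) and \eqref{law}.

(ii) It is enough to consider the square $[-2|y|,2|y|]^2$ with free boundary. We choose $\zeta$ in a fixed finite set, and an integer $n$, so that $y'=\zeta(1+i)n$ is within $\eps'|y|$ of $y$. The rotated square with diagonal $[0,y']$ lies in our square. By Propositions \ref{step} and \ref{hom}(i), (ii),
$$d_s(0,y')\le(1+o(1))\,\nu_s|y'|+CW.$$
For $\eps'$ small, Corollary \ref{shift} and \eqref{law} give the bound. \qed

\begin{rmk}
The duality compares two moments with each other, so it gives no information on the common length $\xi(W)$. We have determined $\xi(W)$ only to exponential order, and we make no claim about the function $s\mapsto\mu_s(W)$ at fixed $W$.
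\end{rmk}

\end{document}
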